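# Robust PCA and Matrix Completion with a Constant Fraction of Adversarial Corruptions

Claude

*Autonomous unpublished manuscript*

## Abstract

In robust PCA and robust matrix completion, an adversary overwrites a fraction $\alpha$ of the observed entries in each row and column of an $n\times n$ matrix of unknown rank $r^\star$. Existing guarantees, convex and nonconvex, need $\alpha\lesssim1/r^\star$, even when the singular subspaces are random. We give a polynomial-time algorithm that passes this barrier. For random singular subspaces, it tolerates a *constant* $\alpha$ at every rank $r^\star\le\sqrt n$, and $\alpha\asymp\sqrt n/(r^\star\log^2n)$ at larger ranks. It needs only $nr^\star\,\mathrm{polylog}(n)$ observed entries, and the adversary may see all of them before choosing what to corrupt. The algorithm is a preconditioned trust-region method with matrix-valued damping. It halves the error at every iteration from any initial point, does not use the rank, is unaffected by ill-conditioning, and is stable under noise. Under the planted sparse vector conjecture, its corruption tolerance is optimal among polynomial-time algorithms, up to logarithmic factors.

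## 1 Introduction

Low-rank recovery is hardest when the rank $r^\star$ of the ground truth $M^\star$ is unknown and its singular values are spread over many scales. For matrix sensing, Zhang, Fattahi and Zhang [1] handled both difficulties with a preconditioner whose damping tracks the current error. They left matrix completion and robust PCA as open directions.

These problems bring a third difficulty. Suppose that an adversary may overwrite a fraction $\alpha$ of each row and column. Known guarantees then require $\alpha\lesssim1/(\mu r^\star)$ or less, where $\mu\ge1$ is the incoherence [2–9]. The tolerated fraction therefore vanishes as the rank grows. Constant fractions are known to be tolerable when the corrupted *locations are random* [10].

In this paper, we determine how much adversarial corruption a typical low-rank matrix can withstand in polynomial time. Let the row and column spaces of $M^\star$ be uniformly random, and let its singular values be arbitrary. We prove that $O(n(r^\star+\log n)\log^4n)$ random entries suffice for recovery whenever

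$$
\alpha\le c\quad\text{and}\quad r^\star\le\sqrt n,\qquad\text{or}\qquad \alpha\le\frac{c\sqrt n}{r^\star\log^2n}\quad\text{and}\quad\sqrt n<r^\star\le cn. \tag{1}
$$

This improves on $1/r^\star$ by a factor of order $r^\star$ in the first range, and of order $\sqrt n/\log^2n$ in the second. To our knowledge, both ranges are new even when every entry is observed. Conversely, a polynomial-time algorithm for $\alpha r^\star\ge\sqrt n\,\mathrm{polylog}(n)$ would refute a conjecture of Mao and Wein [15].

The result follows from a convergence theorem for deterministic matrices. Its main hypothesis is a checkable certificate that no vector in either singular subspace concentrates on $\alpha n$ coordinates.

Our algorithm borrows the damping principle of [1], but it is not a gradient method. Each iteration solves semidefinite programs (SDPs), and we make no attempt to optimize the running time or the constants.

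## 2 Proposed Algorithm: Preconditioned Trust Regions

Each entry of $M^\star\in\mathbb R^{n\times n}$ belongs to the sample $\Omega$ independently with probability $p$. We observe

$$
Y=(M^\star+N)_\Omega+S .
$$

Here $Z_T$ denotes $Z$ with the entries outside $T$ set to zero, and $N$ is noise. The corruption $S$ is supported in $\Omega$ and has at most $\alpha pn$ nonzeros in each row and column, where $0<\alpha\le1$. Both $S$ and $N$ may depend on $M^\star$ and $\Omega$. Robust PCA is the case $p=1$. Throughout,

$$
k=\lceil\alpha n\rceil,\qquad s=\lfloor\alpha pn\rfloor,\qquad\varepsilon=10^{-3},\qquad\|Z\|_\Omega=p^{-1/2}\|Z_\Omega\|_F .
$$

The algorithm has one parameter $\rho$, which will be set from $p$. One iteration maps $M=M_t$ to $M_{t+1}$ in three steps.

**Flatten.** Minimize $\langle I-P,M^TM\rangle$ over the convex set

$$
\mathcal P=\{P:\ 0\preceq P\preceq I,\ \ P_{ii}\le\rho^2\text{ for all }i,\ \ P\text{ is }k\text{-certified}\}.
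$$

The last constraint (Definition 1) is a tractable way to force every $k\times k$ principal submatrix of $P$ to have norm at most $\varepsilon^2$. Let $\hat V$ be the span of the eigenvectors of the minimizer with eigenvalue at least $1/2$. Obtain $\hat U$ from $MM^T$ in the same way, and set $L=P_{\hat U}MP_{\hat V}$.

**Trim.** Form the residual $R=Y-L_\Omega$. Scan $\Omega$ in decreasing order of $|R_{ij}|$, and select an entry unless its row or its column already contains $s$ selected entries. Let $\hat R$ be $R$ with the selected entries set to zero, and put $\eta=2\|\hat R\|_\Omega$.

**Fit.** Let $M_{t+1}$ minimize $\|X-L-\hat R\|_\Omega$ over the trust region $\mathcal C(L,\eta)$. This is the set of $X$ with $\|X-L\|_F\le\eta$ for which there are $\Gamma,\Gamma'\succeq0$, each of trace at most $\eta^2$, such that

$$
X^Te_ie_i^TX\preceq4\rho^2(L^TL+\Gamma),\qquad Xe_ie_i^TX^T\preceq4\rho^2(LL^T+\Gamma')\qquad\text{for all }i. \tag{2}
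$$

Condition (2) says that each row of $X$ is short after preconditioning by $L^TL+\Gamma$, and likewise for columns. As in [1], the amount of damping is tied to the error and is read off the current loss. The difference is that the damping is a matrix, whose shape is chosen by the optimization. By Schur complements, (2) is a linear matrix inequality in $(X,\Gamma,\Gamma')$.

No rank constraint is imposed anywhere, so the model is fully over-parameterized.

## 3 Background and Related Work

**Notations.** The norms $\|\cdot\|$, $\|\cdot\|_\infty$ and $\|\cdot\|_{2,\infty}$ are the operator (or Euclidean) norm, the largest absolute entry, and the largest row norm. We write $P_W$ for the orthogonal projector onto a subspace $W$, and $D_w=\operatorname{diag}(w)$. The symbols $c$, $C$ and $\lesssim$ refer to absolute constants, and $n$ exceeds an absolute constant. High probability means $1-O(n^{-10})$.

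The column and row spaces of $M^\star$ are $U$ and $V$. The largest diagonal entry of $P_U$ and $P_V$ is $\mu r^\star/n$.

**Definition 1 (Certificate).** Let $F,F'$ be symmetric matrices whose entries are polynomials in $w\in\mathbb R^n$. Write $F\preceq_dF'$ if there is a matrix polynomial $\Phi$ of degree at most $d$ such that

$$
F'(w)-F(w)=\Phi(w)^T\Phi(w)\qquad\text{for all }w\in\{0,1\}^n\text{ with }\textstyle\sum_iw_i=k .
$$

A symmetric matrix $P$ is *$k$-certified* if $D_wPD_w\preceq_3\varepsilon^2I$.

This is an SDP constraint of polynomial size. Indeed, $\Phi^T\Phi$ is linear in a positive semidefinite Gram matrix. Moreover, a polynomial of degree at most six vanishes on the above set of $w$ exactly when it is orthogonal, under the uniform measure on that set, to every monomial of degree at most six.

We analyze exact SDP solutions. The proofs use optimality only through comparison with one feasible point. Hence feasible solutions with objective gap $\xi^2$ in Flatten and $\xi$ in Fit add only $O(\xi)$ to the final error.

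**Adversarial Locations.** Convex programs were analyzed in [3–5], and nonconvex methods in [2, 6–9]. The best corruption level in these papers has order $1/(\mu r^\star)$. With missing entries, Cherapanamjeri, Gupta and Jain [8] reach this level using sample splitting and a sample size quadratic in the rank. Wang and Wei [9] remove the splitting, and need $np\gtrsim\kappa^4(\mu r^\star)^3\log n$ and $\alpha\lesssim(\kappa\mu r^\star)^{-2}$, where $\kappa$ is the condition number.

**Random Locations or No Corruption.** Candès, Li, Ma and Wright [10] tolerate a constant fraction of randomly placed corruptions at nearly linear rank. Without corruption, Cai, Lu and You [11] give nonconvex methods with sample size linear in the rank. Kelner et al. [12] use well-spread singular subspaces, in place of incoherence, to speed up completion.

**Other Related Work.** Barak et al. [13] certified that random subspaces of dimension $O(\sqrt n)$ contain no sparse vectors. Related certificates and algorithms appear in [14–17]. Flatten is close to the constrained PCA relaxation of Awasthi et al. [18], and Trim is a variant of the sorting estimator of Yi et al. [7]. Our sampling lemma follows the chaining scheme of Rudelson and Vershynin [19], and uses Grothendieck's inequality in the manner of Srebro and Shraibman [20].

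## 4 The Incoherence Barrier

A typical analysis of robust PCA combines two estimates. An error matrix with $\alpha n$ nonzeros per row and column has operator norm at most $\alpha n$ times its largest entry. Incoherence then converts an operator-norm error back to an entrywise error, with a factor $\mu r^\star/n$. The round trip contracts only if $\alpha\mu r^\star\lesssim1$.

No analysis based on $\mu$ alone can do better. If $M^\star$ consists of $r^\star$ equal all-ones diagonal blocks, then $\mu=1$, and an adversary with $\alpha=1/r^\star$ can rescale a block without being detected.

Random subspaces have no such blocks, but they present a different obstacle. Consider

$$
Y=GG^T+vv^T, \tag{3}
$$

where $G$ is an $n\times r^\star$ Gaussian matrix and $v$ is spread evenly over $\alpha n$ coordinates. The corrupted matrix has rank $r^\star+1$, so an over-parameterized model fits it with zero residual. When $1/\alpha\le r^\star\le n/2$, it is also about as incoherent as $GG^T$. What exposes the corruption is that the column space of $Y$ contains a sparse vector. Flatten is designed to remove such vectors.

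## 5 Linear Convergence for the Noiseless Case

Entrywise sampling does not satisfy the restricted isometry property (RIP) on all low-rank matrices. We show that it satisfies a substitute on a set that contains all of our error matrices. Define

$$
\|K\|_\diamond=\inf\{\|Q\|_{2,\infty}\|B\|_F:\ K=QB\},
$$

$$
\|Z\|_\star=\max\left\{\|Z\|_F,\ \rho^{-1}\|Z(I-P_V)\|_\diamond,\ \rho^{-1}\|Z^T(I-P_U)\|_\diamond\right\}.
$$

**Definition 2 (Thresholded RIP).** The sample $\Omega$ satisfies *thresholded RIP* if the following holds for all $\tau\ge0$, all $Z$ with $\|Z\|_\star\le\tau$, and all nonnegative vectors $x,y$ with $\|x\|,\|y\|\le\rho\tau$. The matrix $H_{ij}=(|Z_{ij}|-x_i-y_j)_+$ obeys

$$
\big|\,\|H\|_\Omega-\|H\|_F\big|\le\varepsilon\tau/3 .
$$

Taking $x=y=0$ compares $\|Z\|_\Omega$ with $\|Z\|_F$. The thresholds will control the part of $Z$ that an adversary can select.

**Lemma 3 (Sampling).** *Let $\rho^2\ge\mu r^\star/n$. If $p=1$ or $p\ge C\rho^2\log^4n$, then $\Omega$ satisfies thresholded RIP with high probability.*

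The next three lemmas describe the three steps, and assume that $P_U,P_V\in\mathcal P$. We state them with noise for later use, and write

$$
E=M^\star-L,\qquad e=\|E\|_F,\qquad\zeta=\|N\|_\Omega .
$$

Call a subspace *flat* if each of its unit vectors $v$ has $\|v\|_\infty\le2\rho$, and has $\|v_I\|\le2\varepsilon$ whenever $|I|\le k$.

**Lemma 4 (Flattening).** *The subspaces $U,V,\hat U,\hat V$ are flat, and $e\le3\|M-M^\star\|_F$.*

**Lemma 5 (Trust region).** *For every $\eta\ge0$, we have $L\in\mathcal C(L,\eta)$. If $\eta\ge e$, then $M^\star\in\mathcal C(L,\eta)$, and every $X\in\mathcal C(L,\eta)$ has $\|X-M^\star\|_\star\le3\eta$. In particular, $\|E\|_\star\le3e$.*

**Lemma 6 (Trimming).** *Under thresholded RIP, $\|\hat R-E\|_\Omega\le20\varepsilon e+4\zeta$.*

The proofs are in Appendices A–C. Together they give our convergence theorem.

**Theorem 7 (Linear convergence).** *Suppose that $P_U$ and $P_V$ are $\lceil\alpha n\rceil$-certified, that $\rho^2\ge\mu r^\star/n$, and that $p=1$ or $p\ge C\rho^2\log^4n$. Let $N=0$. With high probability over $\Omega$, simultaneously for all admissible $S$ and all initial points $M_0$,*

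$$
\|M_t-M^\star\|_F\le2^{-t}\|M_0-M^\star\|_F\qquad\text{for all }t\ge0 .
$$

*Proof.* Work on the event of Lemma 3. We prove that one iteration halves the error whenever $\zeta\le\varepsilon e$, which includes the noiseless case.

Lemma 5 and thresholded RIP give $|\,\|E\|_\Omega-e|\le\varepsilon e$. Together with Lemma 6, this shows for any $\zeta$ that

$$
|\eta/2-e|\le21\varepsilon e+4\zeta. \tag{4}
$$

When $\zeta\le\varepsilon e$, it follows that $e\le\eta\le3e$, so $M^\star$ is feasible in Fit. Comparing the objective at $M_{t+1}$ and at $M^\star$ yields

$$
\|M_{t+1}-M^\star\|_\Omega\le2\|\hat R-E\|_\Omega\le48\varepsilon e .
$$

Since $\|M_{t+1}-M^\star\|_\star\le3\eta$, thresholded RIP and Lemma 4 give

$$
\|M_{t+1}-M^\star\|_F\le48\varepsilon e+\varepsilon\eta\le51\varepsilon e\le\tfrac12\|M_t-M^\star\|_F.\qquad\square
$$

We may always use the largest permitted $\rho$, namely $\rho^2=p/(C\log^4n)$, or $\rho=1$ if $p=1$. The algorithm then needs only $p$ and $\alpha$. It can be started at $M_0=0$.

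It remains to find certificates. Our first criterion is deterministic. Let $J=I-\mathbf 1\mathbf 1^T/n$, and let $\circ$ denote the entrywise product.

**Proposition 8 (Spectral certificate).** *Let $P$ be an orthogonal projector and set $\nu=n\|J(P\circ P)J\|$. Then $\nu\le n\max_iP_{ii}$, and $P$ is $k$-certified whenever $k\le cn/(1+\nu)$.*

Thus $\mu r^\star$ in the classical corruption bound can be replaced by $1+\nu$, which is at most $2\mu r^\star$ and can be far smaller. Reaching the full range (1) takes a certificate of higher degree.

**Theorem 9 (Random subspaces).** *Let $P$ project onto a uniformly random subspace of dimension $r^\star$, and assume (1). With high probability, $P$ is $\lceil\alpha n\rceil$-certified and $\max_iP_{ii}\lesssim(r^\star+\log n)/n$.*

These two results are proved in Appendices D and E. Combining Theorems 7 and 9 gives our main result.

**Corollary 10 (Recovery under adversarial corruption).** *Let $U$ and $V$ each be uniformly distributed, possibly dependent on each other, and jointly independent of $\Omega$. Assume (1), and let $p=1$ or $np\ge C(r^\star+\log n)\log^4n$. With high probability, for every $M^\star$ with these singular subspaces and every admissible $S$, the noiseless iterates started at zero satisfy*

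$$
\|M_t-M^\star\|_F\le2^{-t}\|M^\star\|_F\qquad\text{for all }t\ge0 .
$$

## 6 Extension to Noisy Setting

The same algorithm handles arbitrary noise, without an estimate of its size.

**Theorem 11 (Noisy measurements).** *Under the hypotheses of Theorem 7 on $U,V,\rho$ and $p$, and on the same event, every noise matrix $N$ gives*

$$
\|M_t-M^\star\|_F\le\max\left\{2^{-t}\|M_0-M^\star\|_F,\ \ Cp^{-1/2}\|N_\Omega\|_F\right\}.
$$

*Proof.* If $\zeta\le\varepsilon e$, the error halves, as shown above. Otherwise $e<\zeta/\varepsilon$, and (4) gives $\eta\le3e+8\zeta$. Since $M_{t+1}\in\mathcal C(L,\eta)$, we have $\|M_{t+1}-M^\star\|_F\le e+\eta\le5\zeta/\varepsilon$. The claim follows by induction. $\square$

The noise term is optimal up to a constant. Noise $N=\theta M^\star$ produces the same data as the noiseless ground truth $(1+\theta)M^\star$, and thresholded RIP gives $\zeta\asymp|\theta|\,\|M^\star\|_F$.

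## 7 The Computational Threshold

In the planted sparse vector problem, one observes $\tilde Y=[v,\ G]\,Q$. Here $G\in\mathbb R^{n\times r^\star}$ has independent $\mathcal N(0,1/n)$ entries, and $Q$ is an unknown orthogonal matrix. Each entry of $v$ is independently $\mathcal N(0,1/(\beta n))$ with probability $\beta$, and zero otherwise.

Mao and Wein [15] consider $r^\star\le n/\mathrm{polylog}(n)$. They prove that low-degree polynomials cannot detect $v$ when $\beta r^\star\ge\sqrt n\,\mathrm{polylog}(n)$. They conjecture that no polynomial-time algorithm estimates $v$ consistently in this regime.

**Proposition 12 (Reduction).** *Let $p=1$ and $\alpha n\to\infty$. Suppose that a polynomial-time algorithm recovers $M^\star=GG^T$ to relative Frobenius error $1/n$, with probability $1-o(1)$, against every admissible adversary. Then the planted vector with $\beta=\alpha/2$ can be estimated consistently, up to sign, in polynomial time.*

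*Proof.* We have $\tilde Y\tilde Y^T=GG^T+vv^T$, as in (3). With probability $1-o(1)$, the vector $v$ has at most $\alpha n$ nonzeros, $\|v\|=1+o(1)$, and $\|GG^T\|_F\lesssim\sqrt n$. Then $S=vv^T$ is admissible, and the output $\hat M$ satisfies $\|\tilde Y\tilde Y^T-\hat M-vv^T\|_F=o(1)$. A leading singular vector of $\tilde Y\tilde Y^T-\hat M$ estimates $\pm v$. $\square$

Under the conjecture, the polynomial-time threshold is therefore

$$
\alpha\approx\min\{1,\ \sqrt n/r^\star\}
$$

up to logarithmic factors. This separates adversarial from random locations, since the latter allow constant $\alpha$ at nearly linear rank [10].

The obstruction is purely computational. Theorem 7 uses the certificate only to bound the $k\times k$ principal submatrices of $P$. Given exponential time, we could impose those bounds directly. By a union bound, a random subspace satisfies them whenever $\alpha\le c$ and $r^\star\le cn$.

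## 8 Conclusions

For typical low-rank matrices, the $1/r^\star$ limit on adversarial corruption can be replaced by $\min\{1,\sqrt n/r^\star\}$, up to logarithmic factors above rank $\sqrt n$. This holds with nearly minimal sampling, unknown rank and arbitrary conditioning. The recovery results are unconditional, while their computational optimality rests on the planted sparse vector conjecture. It remains open whether the same range can be reached at the per-iteration cost of preconditioned gradient descent.

## References

[1] G. Zhang, S. Fattahi, R. Y. Zhang. Preconditioned gradient descent for over-parameterized nonconvex matrix factorization. NeurIPS, 2021. arXiv:2504.09708.

[2] T. Tong, C. Ma, Y. Chi. Accelerating ill-conditioned low-rank matrix estimation via scaled gradient descent. JMLR, 2021.

[3] V. Chandrasekaran, S. Sanghavi, P. Parrilo, A. Willsky. Rank-sparsity incoherence for matrix decomposition. SIAM J. Optim., 2011.

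[4] D. Hsu, S. Kakade, T. Zhang. Robust matrix decomposition with sparse corruptions. IEEE Trans. Inf. Theory, 2011.

[5] Y. Chen, A. Jalali, S. Sanghavi, C. Caramanis. Low-rank matrix recovery from errors and erasures. IEEE Trans. Inf. Theory, 2013.

[6] P. Netrapalli, U. N. Niranjan, S. Sanghavi, A. Anandkumar, P. Jain. Non-convex robust PCA. NeurIPS, 2014.

[7] X. Yi, D. Park, Y. Chen, C. Caramanis. Fast algorithms for robust PCA via gradient descent. NeurIPS, 2016.

[8] Y. Cherapanamjeri, K. Gupta, P. Jain. Nearly optimal robust matrix completion. ICML, 2017.

[9] T. Wang, K. Wei. Leave-one-out analysis for nonconvex robust matrix completion with general thresholding functions. arXiv:2407.19446.

[10] E. Candès, X. Li, Y. Ma, J. Wright. Robust principal component analysis? J. ACM, 2011.

[11] J.-F. Cai, X. Lu, J. You. Near-optimal nonconvex matrix completion. arXiv:2609.17048.

[12] J. Kelner, J. Li, A. Liu, A. Sidford, K. Tian. Matrix completion in almost-verification time. FOCS, 2023.

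[13] B. Barak, F. Brandão, A. Harrow, J. Kelner, D. Steurer, Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. STOC, 2012.

[14] S. Hopkins, T. Schramm, J. Shi, D. Steurer. Fast spectral algorithms from sum-of-squares proofs: tensor decomposition and planted sparse vectors. STOC, 2016.

[15] C. Mao, A. Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081.

[16] T. d'Orsi, P. Kothari, G. Novikov, D. Steurer. Sparse PCA: algorithms, adversarial perturbations and certificates. FOCS, 2020.

[17] V. Guruswami, J.-T. Hsieh, P. Raghavendra. Certifying Euclidean sections and finding planted sparse vectors beyond the $\sqrt n$ dimension threshold. FOCS, 2024.

[18] P. Awasthi, V. Chatziafratis, X. Chen, A. Vijayaraghavan. Adversarially robust low dimensional representations. COLT, 2021.

[19] M. Rudelson, R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. Comm. Pure Appl. Math., 2008.

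[20] N. Srebro, A. Shraibman. Rank, trace-norm and max-norm. COLT, 2005.

[21] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.

[22] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

[23] R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann. Sharp bounds on the rate of convergence of the empirical covariance matrix. arXiv:1012.0294.

[24] G. Pisier. *Introduction to Operator Space Theory*. Cambridge University Press, 2003.

[25] A. Bandeira, K. Lucca, P. Nizić-Nikolac, R. van Handel. Matrix chaos inequalities and chaos of combinatorial type. STOC, 2025.

## Appendix A: Proof of the Sampling Lemma (Lemma 3)

The case $p=1$ is trivial. By homogeneity, take $\tau=1$, and let $\mathcal H$ be the set of matrices $H$ in Definition 2. Write $\mathcal N(\cdot,u)$ for the covering number at radius $u$ in $\|\cdot\|_\infty$.

The functional $\|\cdot\|_\diamond$ dominates $\|\cdot\|_\infty$. It also obeys the triangle inequality: rescale each factorization so that $\|Q\|_{2,\infty}=\|B\|_F$, and concatenate. Splitting $Z=ZP_V+Z(I-P_V)$ shows that every $H\in\mathcal H$ has $\|H\|_\infty\le2\rho$. Also $\|H\|_F\le1$ and $0\in\mathcal H$.

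**Step I. A covering bound.** Let $\mathcal K=\{K:\|K\|_\diamond<1,\ \|K^T\|_\diamond<1\}$. We claim that

$$
\log\mathcal N(\mathcal K,u)\lesssim u^{-2}\log^2n. \tag{5}
$$

Each $K\in\mathcal K$ has two representations

$$
K_{ij}=\langle a_i,q'_j\rangle=\langle q_i,b_j\rangle,\qquad\|q_i\|,\|q_j'\|\le1,\qquad\sum_i\|a_i\|^2\le1,\quad\sum_j\|b_j\|^2\le1 .
$$

Sort the rows and the columns so that $\|a_i\|\le i^{-1/2}$ and $\|b_j\|\le j^{-1/2}$. For $m=1,2,4,\dots$, the rectangles

$$
\{m\le i<2m,\ j<2m\}\qquad\text{and}\qquad\{i<m,\ m\le j<2m\}
$$

partition the entries. Use the first representation on the first rectangle, and the second on the second. On either one, $\sqrt m\,K$ is a matrix of inner products between vectors of norm at most one.

If $m\ge u^{-2}$, approximate the rectangle by zero. Otherwise, use Grothendieck's inequality, which says that such a matrix of inner products lies in twice the convex hull of the rank-one sign matrices. Draw $\ell=\lceil C\log n/(mu^2)\rceil$ terms independently from this convex combination. By Hoeffding's inequality and a union bound, with positive probability their average, multiplied by $2/\sqrt m$, is within $u$ of $K$ on the whole rectangle.

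This approximant is specified by at most $4m$ row and column labels and $4m\ell$ signs. The logarithm of the number of choices is $O(m\log n+m\ell)=O(u^{-2}\log n)$. There are $O(\log n)$ rectangles, which proves (5).

**Step II. Covering $\mathcal H$.** Decompose

$$
Z=ZP_V+P_UZ(I-P_V)+K,\qquad K=(I-P_U)Z(I-P_V).
$$

Since $\|P_U\|_{2,\infty}\le\rho$, we have $\|K\|_\diamond\le\|Z(I-P_V)\|_\diamond+\rho\|Z\|_F\le2\rho$. Likewise $\|K^T\|_\diamond\le2\rho$. Hence $K\in3\rho\,\mathcal K$.

Each of $ZP_V$, $P_UZ(I-P_V)$, $x$ and $y$ lies in the image of a Euclidean unit ball under a fixed linear map whose coordinate functionals have norm at most $\rho$. The dual Sudakov inequality [21, §3.3] covers the Euclidean unit ball, in any seminorm $|\cdot|$, by $\exp(C(\mathbb E|g|)^2/u^2)$ balls of radius $u$, where $g$ is standard Gaussian. Here $\mathbb E|g|\lesssim\rho\sqrt{\log n}$.

The matrix $H$ is 1-Lipschitz in each of these five pieces with respect to $\|\cdot\|_\infty$. Therefore $\log\mathcal N(\mathcal H,u)\lesssim\rho^2u^{-2}\log^2n$. For $u\le\rho/n$, use instead the grid bound $n^2\log(3\rho/u)$. Together these give

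$$
\int_0^{2\rho}\sqrt{\log\mathcal N(\mathcal H,u)}\,du\lesssim\rho\log^2n. \tag{6}
$$

**Step III. Chaining.** Let $\Psi=\sup_{H\in\mathcal H}|\,\|H\|_\Omega^2-\|H\|_F^2|$ and $q=\lceil10\log n\rceil$. Symmetrization with independent signs $\sigma_{ij}$ gives

$$
\|\Psi\|_{L^q}\le\frac2p\,\Big\|\sup_{H\in\mathcal H}\Big|\sum_{(i,j)\in\Omega}\sigma_{ij}H_{ij}^2\Big|\,\Big\|_{L^q}.
$$

Conditionally on $\Omega$, this process has sub-Gaussian increments for the metric

$$
\|(H\circ H-H'\circ H')_\Omega\|_F\le2\sqrt{p(1+\Psi)}\,\|H-H'\|_\infty .
$$

The tail form of Dudley's inequality [22, Theorem 8.1.6] bounds the conditional $L^q$ norm of the supremum by a constant times the entropy integral plus $\sqrt q$ times the diameter. By (6),

$$
\|\Psi\|_{L^q}\lesssim\frac{\rho\log^2n}{\sqrt p}\,\big(1+\|\Psi\|_{L^q}\big)^{1/2}.
$$

If $p\ge C\rho^2\log^4n$ with $C$ large, then $\|\Psi\|_{L^q}\le\varepsilon^2/27$. Markov's inequality gives $\Psi\le\varepsilon^2/9$ with probability at least $1-3^{-q}\ge1-n^{-10}$. Finally, $|\,\|H\|_\Omega-\|H\|_F|\le\sqrt\Psi$. $\square$

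## Appendix B: Proofs of Flattening and Trust Region (Lemmas 4 and 5)

*Proof of Lemma 4.* The minimizer $P$ satisfies

$$
P_{\hat V}\preceq2P,\qquad I-P_{\hat V}\preceq2(I-P).
$$

A unit vector $v\in\hat V$ thus has $vv^T\preceq2P$. This gives $v_i^2\le2\rho^2$, and $\|v_I\|^2\le2\varepsilon^2$ for $|I|\le k$. The same argument applies to $\hat U$, and to $U$ and $V$ because $P_U,P_V\in\mathcal P$.

Put $\Delta=\|M-M^\star\|_F$. Since $P_V$ is feasible,

$$
\|M(I-P_{\hat V})\|_F^2\le2\langle I-P,M^TM\rangle\le2\|M(I-P_V)\|_F^2\le2\Delta^2 .
$$

Similarly, $\|(I-P_{\hat U})M\|_F^2\le2\Delta^2$. The two terms of

$$
M-L=(I-P_{\hat U})M+P_{\hat U}M(I-P_{\hat V})
$$

are orthogonal, so $\|M-L\|_F\le2\Delta$ and $e\le3\Delta$. $\square$

*Proof of Lemma 5.* We treat rows, as columns are symmetric. For any vector $z$, we have $Lz\in\hat U$, so $(e_i^TLz)^2\le4\rho^2\|Lz\|^2$. Hence $L$ satisfies (2) with $\Gamma=0$.

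Now let $\eta\ge e$. Since $M^\star z\in U$,

$$
(e_i^TM^\star z)^2\le\rho^2\|M^\star z\|^2\le2\rho^2\big(\|Lz\|^2+\|Ez\|^2\big).
$$

Hence $M^\star$ satisfies (2) with $\Gamma=E^TE$, whose trace is $e^2\le\eta^2$.

Take any $X\in\mathcal C(L,\eta)$, and put $\Theta=L^TL+\Gamma$ for its damping matrix $\Gamma$. By (2), $X=Q\Theta^{1/2}$ with $\|Q\|_{2,\infty}\le2\rho$. Since $M^\star(I-P_V)=0$,

$$
(X-M^\star)(I-P_V)=Q\cdot\Theta^{1/2}(I-P_V),
$$

$$
\|\Theta^{1/2}(I-P_V)\|_F^2\le\|E(I-P_V)\|_F^2+\operatorname{tr}\Gamma\le2\eta^2 .
$$

Thus $\|(X-M^\star)(I-P_V)\|_\diamond\le3\rho\eta$. Also $\|X-M^\star\|_F\le2\eta$, so $\|X-M^\star\|_\star\le3\eta$. The last claim is the case $X=L$, $\eta=e$. $\square$

## Appendix C: Proof of Trimming (Lemma 6)

Let $T^\star$ be the support of $S$, let $\hat T$ be the selected set, and put $T=T^\star\cup\hat T$. Then $T\subseteq\Omega$ has at most $2s\le2pk$ entries in each row and column.

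**Step I. The error is small on $T$.** Set $\lambda=2\min\{\rho,\varepsilon/\sqrt k\}$. Every $v$ in a flat subspace satisfies

$$
\big\|(|v|-\lambda\|v\|)_+\big\|\le2\varepsilon\|v\|. \tag{7}
$$

If $\lambda=2\rho$, the left side is zero. Otherwise, flatness bounds the $k$-th largest entry of $|v|$ by $\lambda\|v\|$, so only the $k$ largest entries contribute.

Write $E=A+B$ with $A=P_UE$ and $B=-(I-P_U)L$. The columns of $A$ lie in $U$, the rows of $B$ lie in $\hat V$, and $\|A\|_F^2+\|B\|_F^2=e^2$. Define

$$
x_i=\lambda\|B^Te_i\|,\qquad y_j=\lambda\|Ae_j\|,\qquad H_{ij}=(|E_{ij}|-x_i-y_j)_+ .
$$

Since $H_{ij}\le(|B_{ij}|-x_i)_++(|A_{ij}|-y_j)_+$, inequality (7) gives

$$
\|H\|_F\le2\varepsilon(\|A\|_F+\|B\|_F)\le3\varepsilon e .
$$

We have $\|x\|^2+\|y\|^2=\lambda^2e^2\le4\rho^2e^2$ and $\|E\|_\star\le3e$. Thresholded RIP with $\tau=3e$ therefore gives $\|H\|_\Omega\le4\varepsilon e$. Moreover,

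$$
\frac1p\sum_{(i,j)\in T}(x_i+y_j)^2\le4k\big(\|x\|^2+\|y\|^2\big)\le16\varepsilon^2e^2 .
$$

As $|E_{ij}|\le x_i+y_j+H_{ij}$, we conclude that $\|E_T\|_\Omega\le8\varepsilon e$.

**Step II. Missed corruptions are small.** Each entry of $T^\star\setminus\hat T$ was rejected because its row or its column was already full. Assign it to such a row or column.

A full row contains $s$ entries of $\hat T$ and at most $s$ entries of $T^\star$. It therefore contains at least as many entries of $\hat T\setminus T^\star$ as of $T^\star\setminus\hat T$. Each selected entry in that row is at least as large in magnitude as each entry assigned to the row. The same holds for columns. Summing over rows and columns,

$$
\|R_{T^\star\setminus\hat T}\|_F^2\le2\|R_{\hat T\setminus T^\star}\|_F^2\le2\|(E+N)_T\|_F^2,
$$

where we used $R=E+N$ on $\Omega\setminus T^\star$. Finally,

$$
\hat R-E_\Omega=N_\Omega+R_{T^\star\setminus\hat T}-(E+N)_T .
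$$

Hence $\|\hat R-E\|_\Omega\le\zeta+(1+\sqrt2)(8\varepsilon e+\zeta)\le20\varepsilon e+4\zeta$. $\square$

## Appendix D: Preliminaries for Certificates, and Proof of Proposition 8

All polynomial identities below are understood on the set where $w_i^2=w_i$ and $\sum_iw_i=k$. The relation $\preceq_d$ is transitive and is preserved by sums. Conjugating by a matrix of degree one, or multiplying by $w_i=w_i^2$, raises $d$ by at most one. A scalar inequality may be multiplied by $I$. We use four rules.

**(a)** If $z(w)$ is a vector of degree at most $d$ and $\mathbf M$ is a constant matrix, then $z^T\mathbf Mz\preceq_d\|\mathbf M\|\,\|z\|^2$.

**(b)** If $A$ has degree at most $d$, then $A^TA\preceq_d\|A\|_F^2I$. Indeed, for each row $a$ of $A$,

$$
\|a\|^2I-aa^T=\sum_{i<j}(a_ie_j-a_je_i)(a_ie_j-a_je_i)^T .
$$

**(c)** If $A$ is square of degree at most $d$, and $A^TA\preceq_d\theta^2I$ with $\theta>0$, then $A+A^T\preceq_d2\theta I$. Indeed,

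$$
\theta(2\theta I-A-A^T)=(\theta I-A)^T(\theta I-A)+(\theta^2I-A^TA).
$$

**(d)** If $F$ is a constant matrix with $P\preceq FF^T$ and $F^TD_wF\preceq_2\varepsilon^2I$, then $P$ is $k$-certified. Indeed, with $A=D_wF$ we have $D_wPD_w\preceq_1AA^T$ and

$$
\varepsilon^2(\varepsilon^2I-AA^T)=(\varepsilon^2I-AA^T)^2+A(\varepsilon^2I-A^TA)A^T .
$$

*Proof of Proposition 8.* The matrix $P\circ P$ is symmetric and nonnegative, with row sums $P_{ii}$. This gives $\nu\le n\max_iP_{ii}$.

Write $P=FF^T$ with $F^TF=I$, and let $B=F^TD_wF-(k/n)I$. Then $B=F^TD_{Jw}F$, so by (a),

$$
\|B\|_F^2=w^TJ(P\circ P)Jw\preceq_1\nu k/n .
$$

Suppose that $(1+\nu)k/n\le\varepsilon^4/4$. Rules (b) and (c) give $B\preceq_1(\varepsilon^2/2)I$. Hence $F^TD_wF\preceq_1\varepsilon^2I$, and (d) applies. $\square$

## Appendix E: Proof for Random Subspaces (Theorem 9)

Realize the subspace as the range of an $n\times r^\star$ standard Gaussian matrix $G$, with rows $g_i$. Since $r^\star\le n/4$, with high probability $\sigma_{\min}(G)\ge\sqrt n/4$. Then

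$$
P\preceq(16/n)\,GG^T, \tag{8}
$$

and the bound on $P_{ii}$ follows from the chi-square tail bound.

If $r^\star<\lfloor\sqrt n\rfloor$, append independent Gaussian columns until $G$ has $\lfloor\sqrt n\rfloor$ columns. This preserves (8). Let $r$ be the number of columns, and define

$$
\xi_i=g_ig_i^T-I_r,\qquad B=\sum_iw_i\xi_i=G^TD_wG-kI_r .
$$

For small $c$, condition (1) gives $k\le\varepsilon^2n/32$. By (8) and (d), it suffices to prove $B\preceq_2(\varepsilon^2n/32)I$. By (c), this follows from

$$
B^2\preceq_2(\varepsilon^2n/32)^2I. \tag{9}
$$

### E.1 Rank at most $\sqrt n$

We use the following consequence of [23, Theorem 1]. Let $X_1,\dots,X_n$ be independent vectors in $\mathbb R^d$, with $d\le n$. Suppose that $\|\langle X_i,z\rangle\|_{\psi_1}\le C$ for all unit $z$, and that $\mathbb P(\max_i\|X_i\|>C\sqrt d)\le\exp(-\sqrt d)$. Then the matrix with columns $X_i$ has norm $O(\sqrt n)$ with probability at least $1-2\exp(-c\sqrt d)$.

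Apply this to the $\xi_i$, viewed in the space of symmetric matrices. Its dimension is $d=r(r+1)/2\in[n/4,n]$.

- For the first hypothesis, diagonalizing $Z$ writes $\langle\xi_i,Z\rangle$ as a weighted sum of independent centered chi-square variables. Its $\psi_1$ norm is $O(\|Z\|_F)$.
- For the second, use $\|\xi_i\|_F\le\|g_i\|^2+\sqrt r$ and $\mathbb P(\|g_i\|^2>8r)\le\exp(-2r)$.

Rule (a) now gives $\|B\|_F^2\preceq_1Cnk$. By (b), this proves (9) when $k/n$ is a sufficiently small constant.

### E.2 Rank above $\sqrt n$

Let $h$ be a large constant to be chosen, and assume $\sqrt n<r\le n/h$. The constants $C$ below do not depend on $h$. Partition $\{1,\dots,n\}$ into sets $I_1,\dots,I_h$ of size at most $2n/h$. Let $G_a$ be $G$ with the rows outside $I_a$ set to zero, and let $B_a=\sum_{i\in I_a}w_i\xi_i$. Standard Gaussian tail bounds give, with high probability,

$$
\|G_a\|^2\le Cn/h,\qquad\|g_i\|^2\le2r,\qquad\langle g_i,g_j\rangle^2\le Cr\log n\quad(i\ne j). \tag{10}
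$$

We need one more estimate, whose proof is deferred to Section E.3.

**Lemma 13 (Four-cycle bound).** *For $a\ne b$, let $\mathbf M$ have rows and columns indexed by $I_a\times I_b$, with*

$$
\mathbf M_{(i_1,i_3),(i_2,i_4)}=\mathbf 1\{i_1\ne i_2,\ i_3\ne i_4\}\,\operatorname{tr}(\xi_{i_1}\xi_{i_2}\xi_{i_3}\xi_{i_4}).
$$

*If $\sqrt n\le r\le n$, then $\|\mathbf M\|\le Cnr^2\log^4n$ with high probability.*

We bound $B^2=\sum_aB_a^2+\sum_{a<b}(B_aB_b+B_bB_a)$ term by term.

**Step I. Diagonal terms.** Write $B_a=A-mI$, where $A=G_a^TD_wG_a$ and $m=\sum_{i\in I_a}w_i$. Using $I-D_w=(I-D_w)^2$, we get

$$
A^2\preceq_1\|G_a\|^2A\preceq_1\|G_a\|^4I,\qquad m^2\preceq_1|I_a|\,m\preceq_1|I_a|^2 .
$$

Since $B_a^2\preceq_12A^2+2m^2I$, it follows that $\sum_aB_a^2\preceq_1(Cn^2/h)I$.

**Step II. Cross terms.** Fix $a\ne b$, and let $\Lambda_a=\sum_{i\in I_a}w_i\xi_i^2$. Then

$$
\|B_aB_b\|_F^2=\operatorname{tr}\big[(B_a^2-\Lambda_a)(B_b^2-\Lambda_b)\big]+\operatorname{tr}(\Lambda_aB_b^2)+\operatorname{tr}(B_a^2\Lambda_b)-\operatorname{tr}(\Lambda_a\Lambda_b).
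$$

The subtracted term equals $\sum_{i\in I_a,j\in I_b}(w_iw_j)^2\|\xi_i\xi_j\|_F^2$. It is a sum of squares and can be dropped.

The first term equals $z^T\mathbf Mz$, where $z=(w_iw_j)_{i\in I_a,j\in I_b}$. Since $\|z\|^2\preceq_2k^2$, rule (a) and Lemma 13 give

$$
z^T\mathbf Mz\preceq_2Ck^2nr^2\log^4n .
$$

The second term equals $\sum_{i\in I_a}w_i\|\xi_iB_b\|_F^2$. For a real vector $v$, put $B_b(v)=\sum_{j\in I_b}v_j\xi_j$. By (10), for every $i\in I_a$,

$$
\|B_b(v)g_i\|\le\Big(\|G_b\|\max_{j\in I_b}|\langle g_i,g_j\rangle|+\sqrt n\,\|g_i\|\Big)\|v\|\le C\sqrt{nr\log n}\,\|v\|,
$$

$$
\|B_b(v)\|_F\le\Big(\|G_b\|\max_j\|g_j\|+\sqrt{nr}\Big)\|v\|\le C\sqrt{nr}\,\|v\| .
$$

Hence the quadratic form $\|\xi_iB_b(v)\|_F^2$ is at most $Cnr^2\log n\,\|v\|^2$. Apply (a), multiply by $w_i$, and sum over $i\in I_a$. This gives $\operatorname{tr}(\Lambda_aB_b^2)\preceq_2Ck^2nr^2\log n$. The third term is symmetric.

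Altogether, $\|B_aB_b\|_F^2\preceq_2\theta^2$ with $\theta=Ckr\sqrt n\log^2n$. Rules (b) and (c) yield $B_aB_b+B_bB_a\preceq_22\theta I$.

**Step III. Conclusion.** Summing the two bounds,

$$
B^2\preceq_2C\left(n^2/h+h^2kr\sqrt n\log^2n\right)I .
$$

Condition (1) gives $kr\sqrt n\log^2n\le2cn^2$ for large $n$. Choosing $h$ large and then $c$ small proves (9). $\square$

### E.3 Proof of the Four-Cycle Bound (Lemma 13)

We use the method of decoupling and flattenings for matrix chaos; see [25].

**Step I. Decoupling.** Write $G=8^{-1/2}\sum_{j=1}^8G^{(j)}$, where the $G^{(j)}$ are independent standard Gaussian matrices. For $j\ne j'$,

$$
\mathbb E\big[g_i^{(j)}g_i^{(j')T}\,\big|\,G\big]=\xi_i/8 .
$$

Define $\tilde{\mathbf M}$ like $\mathbf M$, but replace the $j$-th factor $\xi_{i_j}$ by $g_{i_j}^{(2j-1)}g_{i_j}^{(2j)T}$. In a nonzero entry the four indices $i_j$ are distinct, so the four factors are conditionally independent given $G$. Therefore $\mathbf M=8^4\,\mathbb E[\tilde{\mathbf M}\mid G]$. By Jensen's inequality, it suffices to bound the moments of $\|\tilde{\mathbf M}\|$.

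The nonzero entries of $\tilde{\mathbf M}$ are

$$
\sum_{c_1,\dots,c_4=1}^r\ \prod_{j=1}^4G^{(2j-1)}_{i_j,c_{j-1}}\,G^{(2j)}_{i_j,c_j},\qquad c_0=c_4 .
$$

**Step II. Reduction to flattenings.** The noncommutative Khintchine inequality [24, §9.8] states the following. For independent standard Gaussians $\gamma_l$, fixed matrices $A_l$, and the Schatten norm $S_q$ with $q\ge2$,

$$
\Big(\mathbb E\Big\|\sum_l\gamma_lA_l\Big\|_{S_q}^q\Big)^{1/q}\le C\sqrt q\,\max\Big\{\big\|[A_1\ A_2\ \cdots]\big\|_{S_q},\ \big\|[A_1^T\ A_2^T\ \cdots]\big\|_{S_q}\Big\}.
$$

Apply it to $G^{(1)},\dots,G^{(8)}$ in turn, with $q=\lceil10\log n\rceil$. Each application appends the index pair of one Gaussian factor either to the row index or to the column index. The result is $2^8$ deterministic zero-one matrices, called flattenings. Their dimensions are polynomial in $n$, so their $S_q$ norms are comparable to their operator norms. Hence

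$$
\big(\mathbb E\|\tilde{\mathbf M}\|^q\big)^{1/q}\lesssim\log^4n\cdot\max_{\mathbf F}\|\mathbf F\|, \tag{11}
$$

where $\mathbf F$ ranges over the flattenings.

**Step III. Norm of a flattening.** Each of the variables $i_1,\dots,i_4,c_1,\dots,c_4$ occurs in the row index of $\mathbf F$, in its column index, or in both. Call it *one-sided* if it occurs in only one of them.

The matrix $\mathbf F$ is block diagonal, with one block for each value of the two-sided variables. The number of ones in a block is at most the product of the ranges of the one-sided variables. This product therefore bounds $\|\mathbf F\|^2$.

The variables $i_1,i_3$ always occur in the row index, and $i_2,i_4$ always occur in the column index. Suppose that $u$ of the former and $u'$ of the latter are one-sided. The variable $c_j$ shares one Gaussian factor with $i_j$ and one with $i_{j+1}$, with indices taken cyclically. If both $i_j$ and $i_{j+1}$ are one-sided, these two factors lie on opposite sides, so $c_j$ is two-sided.

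Each of $i_1,i_3$ is adjacent in the cycle to each of $i_2,i_4$. Thus at least $uu'$ of the $c_j$ are two-sided, and

$$
\|\mathbf F\|^2\le n^{u+u'}r^{4-uu'}\le\max\{n^2r^4,\ n^3r^2,\ n^4\}=n^2r^4,
$$

where the last step uses $r^2\ge n$. Substituting into (11) and applying Markov's inequality completes the proof. $\square$
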